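\documentclass[11pt,reqno]{amsart}

\usepackage{mathtools,amssymb,microtype,geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathtt{i}}
\newcommand{\jj}{\mathtt{j}}
\newcommand{\uu}{\mathtt{u}}
\newcommand{\vv}{\mathtt{v}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\QQ}{\mathcal{Q}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\cdimh}{\mathcal{C}dim_H}

\begin{document}

\title[Lowering the dimension of carpets]{Lowering the dimension of
Bedford--McMullen carpets: a short proof with the sharp constant}
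\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anttila proved that a Bedford--McMullen carpet with non-uniform fibres and no
empty or full column is not minimal for conformal dimension. We give a short
proof, in which the new dimension is bounded by summing over one grid at a time.
The resulting bound improves Anttila's, and a separate argument shows that it is
the exact value of the conformal dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{quasisymmetry} is a homeomorphism which distorts ratios of distances in a
controlled way. Such a map can change the Hausdorff dimension $\dimh$, and the
\emph{conformal dimension}
\[
  \cdimh X\coloneqq\inf\{\dimh f(X)\colon f\text{ is a quasisymmetry}\},
\]
which goes back to Pansu \cite{Pansu}, records how far the dimension can be
reduced. It is a basic invariant in the quasisymmetric classification of metric
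spaces, but its value is known for few fractals; see \cite{MackayTyson} for
background.

\subsection{Main results}
Let $1<m<n$ be integers. A \emph{Bedford--McMullen carpet} $X$ is obtained by
cutting the unit square into $m$ columns and $n$ rows, keeping some of the cells,
and repeating the pattern in every cell that was kept. Let $N_i$ be the number of
cells kept in column $i$, and let $N_{\min}$ and $N_{\max}$ be the least and
greatest of these numbers. We always assume that $N_{\min}\geq1$. In terms of the
power means
\[
  M(q)=\Bigl(\frac1m\sum_{i=1}^mN_i^q\Bigr)^{1/q},\qquad q\neq0,
\]
the dimension formula of Bedford \cite{Bedford} and McMullen \cite{McMullen} reads
\begin{equation}\label{eq:bm}
  \dimh X=1+\log_nM(\theta),\qquad\text{where }\theta=\frac{\log m}{\log n}.
\end{equation}

Binder, Hakobyan and Li \cite{BHL} showed that $\cdimh X=\dimh X$ when the carpet
has \emph{uniform fibres}, that is, when $N_{\min}=N_{\max}$. Fraser and Tyson
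\cite{FraserTyson} asked about the non-uniform case, and Anttila
\cite[Theorems A and B]{Anttila} gave the following answer.

\begin{maintheorem}[Anttila]\label{thm:main}
Let $X$ be a Bedford--McMullen carpet with $1\leq N_{\min}\leq N_{\max}<n$.
\begin{enumerate}
\item If $N_{\min}<N_{\max}$, then $\cdimh X<\dimh X$.
\item If $N_{\min}\geq2$, then $\cdimh X\leq1+\frac{\log m}{s\log n}$, where
  $\sum_iN_i^{-s}=1$.
\item If $N_{\min}=1$, then $\cdimh X=1$.
\end{enumerate}
\end{maintheorem}

The purpose of this article is to give a simpler proof of Theorem~\ref{thm:main}.
The simplification also leads to the exact value of the conformal dimension, which
was left open in \cite{Anttila} for $N_{\min}\geq2$. Set
\[
  \tau=\sup\Bigl\{\sigma>0\colon\sum_{i=1}^mN_i^{-\sigma}>\frac mn\Bigr\}.
\]
Thus $\tau=\infty$ if $N_{\min}=1$, and otherwise $\tau$ is the unique solution of
$\sum_iN_i^{-\tau}=m/n$.

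\begin{maintheorem}\label{thm:value}
Let $X$ be a Bedford--McMullen carpet with $1\leq N_{\min}\leq N_{\max}<n$. Then
\[
  \cdimh X=1+\frac1\tau.
\]
\end{maintheorem}

For example, if $m=2$, $n=5$ and $(N_1,N_2)=(2,4)$, then $\dimh X\approx1.662$,
Anttila's bound is approximately $1.620$, and $\cdimh X\approx1.586$.

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:value}]
If $N_{\min}=1$, then $\cdimh X=1$, and by \eqref{eq:bm} this is less than
$\dimh X$ when $N_{\max}>1$. If $N_{\min}\geq2$, then $0<s<\tau$, and the
definitions of $\tau$ and $s$ give
\[
  \frac1\tau=\log_nM(-\tau),\qquad\frac{\log m}{s\log n}=\log_nM(-s).
\]
By the power mean inequality, $M(-\tau)\leq M(-s)\leq M(\theta)$, with strict
inequalities when $N_{\min}<N_{\max}$.
\end{proof}

Only the upper bound in Theorem~\ref{thm:value} was used here, apart from the
inequality $\cdimh X\geq1$ in part (3). That inequality is taken from \cite{BHL}
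in \cite{Anttila}; we prove it directly in Section~\ref{sec:lower}.

\subsection{Obstructions to lowering the dimension}
At small scales a carpet resembles the product of an interval and a Cantor set,
and no quasisymmetry lowers the dimension of such a product \cite{BishopTyson}.
Mackay \cite{Mackay} used this to show that the Assouad dimension
$1+\log_nN_{\max}$ of $X$ cannot be lowered. For the Hausdorff dimension, applying
\cite{BHL} to a subcarpet gives only $\cdimh X\geq1+\log_nN_{\min}$. These two
numbers correspond to the means $M(\infty)$ and $M(-\infty)$, and
Theorem~\ref{thm:value} identifies the intermediate mean which governs the
conformal dimension.

Full columns create a further obstruction, so the hypothesis $N_{\max}<n$ cannot
be dropped from Theorem~\ref{thm:value}. If $m=3$, $n=4$ and
$(N_1,N_2,N_3)=(4,1,4)$, then $\tau=\infty$, but $X$ contains the product of the
middle-third Cantor set with $[0,1]$, and hence $\cdimh X\geq1+\log_32$. We do not
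address whether Theorem~\ref{thm:main}(1) holds for carpets with full columns.

\subsection{Idea of the proof and structure of the article}
We follow Anttila's plan of deforming the horizontal axis by a doubling measure
$\mu$ and using the vertical gaps in $X$ to lift the deformation to the carpet.
The way of locating the gaps, and the passage to an iterate to arrange the
doubling property, also come from \cite{Anttila}. We change both main steps.

In Section~\ref{sec:metric}, the distance between two points is defined as the
measure of a single interval: the lightest one above which the points can be
joined by steps no longer than the interval. This replaces the sums along chains
in \cite{Anttila}, and quasisymmetry follows at once from the existence of gaps.
The definition is a discrete version of the pullback metric of Guo and Williams
\cite{GuoWilliams}.

In Section~\ref{sec:upper}, we let the weights defining $\mu$ vary with the scale.
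The number of approximate squares of height $n^{-\ell}$ above an $m$-adic interval
depends only on the first $\ell$ digits of that interval. We therefore favour the
thin columns in those digits and use equal weights in the remaining ones. This
can be arranged along a sparse sequence of $\ell$, which is enough for Hausdorff
dimension, and the covering sum is then an explicit product. The proof in
\cite{Anttila} uses the same weights at all scales, and needs a self-affine measure
on $X$, its local dimensions, a lemma of McMullen and an optimisation over the
weights. None of these is needed here. Scale-dependent weights are known to
outperform constant ones in another self-affine problem, by work of Das and Simmons
\cite{DasSimmons}.

This completes the proof of the upper bound. The independent
Section~\ref{sec:lower} shows that it is sharp.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quasisymmetric metrics}
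We write $\x=(x_1,x_2)$ for points of $\R^2$ and use the maximum norm $\|\cdot\|$.
A \emph{distortion function} is a homeomorphism
$\eta\colon[0,\infty)\to[0,\infty)$. A metric $d$ on $X$ is \emph{quasisymmetric}
if it induces the usual topology and, for some distortion function $\eta$,
\[
  \frac{d(\x,\y)}{d(\x,\z)}\leq\eta\Bigl(\frac{\|\x-\y\|}{\|\x-\z\|}\Bigr)
  \qquad\text{for all }\x,\y,\z\in X\text{ with }\x\neq\z.
\]
Thus $\cdimh X$ is the infimum of $\dimh(X,d)$ over all such metrics. For
$A\subset\R^2$, we denote by $|A|_d$ the $d$-diameter of $A\cap X$.

\subsection{Carpets and approximate squares}
Let $[m]=\{1,\dots,m\}$. For a word $\ii=i_1\cdots i_k\in[m]^k$, let
$I_\ii\subset[0,1]$ be the closed $m$-adic interval of level $k$ with address
$\ii$, the digits being ordered from left to right. Define the $n$-adic intervals
$J_\jj$, for $\jj\in[n]^k$, in the same way. We write $\ii|_\ell=i_1\cdots i_\ell$
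and $N_\ii=N_{i_1}\cdots N_{i_k}$. If $\Lambda\subset[m]\times[n]$ is the set of
cells kept, then
\[
  X=\bigcap_{k\geq1}\ \bigcup_{(\ii,\jj)\in\Lambda^k}I_\ii\times J_\jj.
\]
Let $K(\ell)\geq\ell$ be the largest integer with $m^{K(\ell)}\leq n^\ell$, and put
$w_\ell=m^{-K(\ell)}$, so that
\begin{equation}\label{eq:width}
  n^{-\ell}\leq w_\ell<mn^{-\ell}.
\end{equation}
The \emph{approximate squares} of level $\ell$ form the cover
\[
  \QQ_\ell=\bigl\{I_\ii\times J_\jj\colon
     \ii\in[m]^{K(\ell)},\ (\ii|_\ell,\jj)\in\Lambda^\ell\bigr\}
\]
of $X$. They have width $w_\ell$ and height $n^{-\ell}$, and exactly
$N_{\ii|_\ell}$ of them lie above $I_\ii$.

\subsection{Doubling measures}
From now on, an \emph{interval} is a closed subinterval $I\subset[0,1]$ of length
$|I|>0$. We call a Borel probability measure $\mu$ on $[0,1]$ \emph{doubling} if,
for some distortion function $\eta$,
\begin{equation}\label{eq:doubling}
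  \mu(I)\leq\eta\bigl(|I|/|I'|\bigr)\,\mu(I')
  \qquad\text{for all intervals with }I\cap I'\neq\emptyset.
\end{equation}
This is equivalent to the usual definition, but we only use \eqref{eq:doubling}.
The next lemma is standard.

\begin{lemma}\label{lem:doubling}
Let $\p^{(1)},\p^{(2)},\ldots$ belong to a finite set of probability vectors in
$(0,1)^m$, each with equal first and last entries. Then the measure defined by
$\mu(I_\ii)=p^{(1)}_{i_1}\cdots p^{(k)}_{i_k}$, for $\ii\in[m]^k$, is doubling.
\end{lemma}

\begin{proof}
All entries lie in $[c,1-c]$ for some $c>0$. Adjacent $m$-adic intervals of the
same level have addresses $\uu\,i\,m\cdots m$ and $\uu\,(i+1)\,1\cdots1$, so their
measures differ by a factor of at most $1/c$. Fix $x\in I\cap I'$ and nested
intervals $I_k\ni x$ of level $k=1,2,\ldots$. If $2m^{-k}\leq|I|<2m^{1-k}$, then
$I$ contains an interval of level $k$ and meets at most $2m+1$ of them, so $\mu(I)$
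is uniformly comparable to $\mu(I_k)$. The same applies to $I'$ with its own level.
Since $c\leq\mu(I_{k+1})/\mu(I_k)\leq1-c$, we obtain \eqref{eq:doubling} with
$\eta(u)=C\max\{u^{-\log_m(1-c)},u^{-\log_mc}\}$ for a suitable constant $C$.
\end{proof}

\section{Quasisymmetric metrics on the carpet}\label{sec:metric}

In this section we prove the following version of \cite[Theorem 3.1]{Anttila}.

\begin{proposition}\label{prop:metric}
Suppose that $N_{\max}<n$ and that $\mu$ is doubling. Then there is a
quasisymmetric metric $d$ on $X$ such that $|Q|_d\leq\mu(I_\ii)$ for every
approximate square $Q=I_\ii\times J_\jj$.
\end{proposition}

Say that an interval $I$ \emph{links} $\x,\y\in X$ if some finite sequence in
$X\cap(I\times\R)$ leads from $\x$ to $\y$ in steps of norm at most $|I|$. The
following lemma says that the projection of $X$ to the horizontal axis is Lipschitz
light in the sense of Cheeger and Kleiner \cite{CheegerKleiner,David}.

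\begin{lemma}\label{lem:gaps}
Suppose that $N_{\max}<n$. If $I$ links $\x$ and $\y$, then
$\|\x-\y\|\leq2n^3|I|$.
\end{lemma}

\begin{proof}
We may assume that $n^{-\ell-3}\leq|I|<n^{-\ell-2}$ for some $\ell\geq0$, since the
claim is trivial for $|I|\geq n^{-2}$. As $m<n$, the interval $I$ meets at most two
$m$-adic intervals of level $\ell+2$, say $I_\uu$ and $I_\vv$, possibly equal. No
column is full, so there are $a,b\in[n]$ with $(u_{\ell+1},a)\notin\Lambda$ and
$(v_{\ell+2},b)\notin\Lambda$. For every $\jj\in[n]^\ell$, neither $(\uu,\jj ab)$
nor $(\vv,\jj ab)$ belongs to $\Lambda^{\ell+2}$, and so $X$ misses
$I\times\operatorname{int}J_{\jj ab}$. Steps of norm at most $|I|<n^{-\ell-2}$
cannot cross this gap. Hence no $J_\jj$ of level $\ell$ lies between $x_2$ and
$y_2$, which gives $|x_2-y_2|<2n^{-\ell}\leq2n^3|I|$. Finally,
$|x_1-y_1|\leq|I|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:metric}]
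Define
\[
  d(\x,\y)=\inf\{\mu(I)\colon I\text{ links }\x\text{ and }\y\}.
\]
This is symmetric. If $I$ links $\x,\y$ and $I'$ links $\y,\z$, then both contain
$y_1$, so $I\cup I'$ is an interval and links $\x,\z$. This proves the triangle
inequality. Any interval which contains $x_1,y_1$ and has length at least
$\|\x-\y\|$ links $\x$ and $\y$ in one step. This gives the bound on $|Q|_d$ and,
by \eqref{eq:doubling} with $I'=[0,1]$, the bound $d(\x,\y)\leq\eta(\|\x-\y\|)$.

Now let $\y,\z\neq\x$. Take an interval $I\ni x_1,y_1$ of length $\|\x-\y\|$, and
any interval $I'$ linking $\x$ and $\z$. Both contain $x_1$, so \eqref{eq:doubling}
and Lemma~\ref{lem:gaps} give
\[
  d(\x,\y)\leq\mu(I)\leq\eta\Bigl(2n^3\frac{\|\x-\y\|}{\|\x-\z\|}\Bigr)\mu(I').
\]
Taking the infimum over $I'$ yields the quasisymmetry inequality. It also yields
$d(\x,\z)>0$, because $\mu(I)>0$ by \eqref{eq:doubling}. Thus $d$ is a metric. The
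identity $(X,\|\cdot\|)\to(X,d)$ is continuous, and hence a homeomorphism by
compactness.
\end{proof}

\section{Upper bound for the conformal dimension}\label{sec:upper}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:value}]
Fix $0<\sigma<\tau$, so that $S\coloneqq\sum_iN_i^{-\sigma}>m/n$, and let
$t=1+1/\sigma$. It suffices to find a quasisymmetric metric $d$ with
$\dimh(X,d)\leq t$.

We first choose the weights. The pattern $\Lambda^b$ defines the same carpet on an
$m^b\times n^b$ grid, again without empty or full columns. The sum of
$N_\ii^{-\sigma}$ over all its columns except the two outermost is
$S^b-N_1^{-\sigma b}-N_m^{-\sigma b}=(1-o(1))S^b$, which exceeds $(m/n)^b$ for
large $b$. We may therefore assume that $\sum_{1<i<m}N_i^{-\sigma}>m/n$. Put
$\widetilde N_1=\widetilde N_m=n$ and $\widetilde N_i=N_i$ for $1<i<m$, and set
\[
  Z=\sum_{i=1}^m\widetilde N_i^{-\sigma}>\frac mn,\qquad
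  p_i=\frac{\widetilde N_i^{-\sigma}}{Z}.
\]
Then $\p=(p_i)$ is a probability vector with $p_1=p_m$. Since $1-\sigma t=-\sigma$,
\begin{equation}\label{eq:weights}
  \sum_{i=1}^mN_ip_i^t\leq Z^{-t}\sum_{i=1}^m\widetilde N_i^{1-\sigma t}=Z^{1-t}.
\end{equation}

Let $1=\ell_0<\ell_1<\cdots$ be integers with $\ell_r>K(\ell_{r-1})$, to be chosen
below. Define
\[
  \p^{(k)}=
  \begin{cases}
    (1/m,\dots,1/m)&\text{if }\ell_r<k\leq K(\ell_r)\text{ for some }r,\\
    \p&\text{otherwise.}
  \end{cases}
\]
Lemma~\ref{lem:doubling} and Proposition~\ref{prop:metric} provide a measure $\mu$
and a quasisymmetric metric $d$. For $\ell=\ell_r$ with $r\geq1$, we have
\[
  \sum_{Q\in\QQ_\ell}|Q|_d^t
  \leq\sum_{\ii\in[m]^{K(\ell)}}N_{\ii|_\ell}\,\mu(I_\ii)^t
  =m^{(1-t)(K(\ell)-\ell)}\prod_{k=1}^{\ell}\sum_{i=1}^mN_i\bigl(p_i^{(k)}\bigr)^t.
\]
By \eqref{eq:weights}, the factors with $k>K(\ell_{r-1})$ are at most $Z^{1-t}$,
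and by \eqref{eq:width}, $m^{K(\ell)-\ell}>m^{-1}(n/m)^\ell$. Hence
\[
  \sum_{Q\in\QQ_{\ell_r}}|Q|_d^t\leq C_r\Bigl(\frac{Zn}{m}\Bigr)^{(1-t)\ell_r},
\]
where $C_r$ depends on $\ell_0,\dots,\ell_{r-1}$ but not on the later terms of the
sequence. Since $Zn/m>1$ and $t>1$, we can choose the $\ell_r$ one after another so
that the right-hand side is at most $1/r$. These covers show that
$\mathcal H^t(X,d)=0$.
\end{proof}

\section{Lower bound for the conformal dimension}\label{sec:lower}

The lower bound rests on the horizontal rows of approximate squares. These are the
building blocks of the Cantor sets used in \cite{BHL}, and the argument below is a
discrete form of the modulus method of \cite{Hakobyan,BHL}. Full columns are
allowed in this section.

Let $d$ be a quasisymmetric metric on $X$ with distortion function $\eta$, and
write $|A|$ for the diameter of $A\cap X$ in the norm $\|\cdot\|$. If
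$A,B\subset X$ intersect and $|B|>0$, then
\begin{equation}\label{eq:diam}
  |A|_d\leq2\eta\bigl(3|A|/|B|\bigr)\,|B|_d.
\end{equation}
Indeed, take $\x\in A\cap B$ and $\z\in B$ with $\|\x-\z\|\geq|B|/3$; then
$d(\x,\y)\leq\eta(3|A|/|B|)\,d(\x,\z)$ for all $\y\in A$. Since no column is empty,
$X$ projects onto $[0,1]$, and by self-affinity $X$ meets every vertical
cross-section of every $Q\in\QQ_\ell$, including its two sides. In particular,
$|Q|=w_\ell$. For $Q=I_\ii\times J_\jj\in\QQ_\ell$, write $N(Q)=N_{\ii|_\ell}$.

Fix $0<\alpha<1$. Choose $h$ so large that $\varepsilon\coloneqq2\eta(3mn^{-h})$
satisfies $\varepsilon^{\alpha-1}\geq2\eta(3)$, and then $L$ so large that
$K(\ell)\geq\ell+h$ for all $\ell\geq L$. We use only the levels
$L,L+h,L+2h,\ldots$. The \emph{children} of $Q=I_\ii\times J_\jj\in\QQ_\ell$ are
the members $Q'$ of $\QQ_{\ell+h}$ contained in $Q$. Their $h$ new vertical digits
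are constrained only by $i_{\ell+1},\dots,i_{\ell+h}$, which are already digits of
$\ii$. So the children form $N_{i_{\ell+1}}\cdots N_{i_{\ell+h}}=N(Q')/N(Q)$
complete rows, each running from the left side of $Q$ to its right side.

\begin{lemma}\label{lem:row}
If $Q_1,\dots,Q_r$ is a row of children of $Q$, then
$\sum_{a=1}^r|Q_a|_d^\alpha\geq|Q|_d^\alpha$.
\end{lemma}

\begin{proof}
Order the row from left to right, and pick $\z_0,\dots,\z_r\in X$ so that
$\z_{a-1}$ and $\z_a$ lie on the left and right sides of $Q_a$. Then
$\|\z_0-\z_r\|=|Q|$, so \eqref{eq:diam} and the triangle inequality give
\[
  |Q|_d\leq2\eta(3)\,d(\z_0,\z_r)\leq2\eta(3)\sum_a|Q_a|_d.
\]
Also $|Q_a|_d\leq\varepsilon|Q|_d$, by \eqref{eq:width} and \eqref{eq:diam}.
Therefore
\[
  \sum_a|Q_a|_d^\alpha\geq(\varepsilon|Q|_d)^{\alpha-1}\sum_a|Q_a|_d
  \geq|Q|_d^\alpha.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:value}]
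Starting from a fixed square of level $L$, we construct a random nested sequence of
squares. At each step we choose a row of children uniformly, and then a child $Q'$
in that row with probability proportional to $|Q'|_d^\alpha$. Let $P(Q)$ be the
probability that $Q$ occurs in the sequence. By Lemma~\ref{lem:row}, the quantity
$P(Q)N(Q)/|Q|_d^\alpha$ does not increase from a square to its child. Hence
$P(Q)\leq C|Q|_d^\alpha/N(Q)$ for a constant $C$.

Let $\mathcal U$ be a countable cover of $X$ by sets $U\subset X$ with
$0<|U|<w_L$. Such covers suffice for computing $\dimh(X,d)$, because $X$ is compact
and has no isolated points. For each $U\in\mathcal U$, take the first of our levels
$\ell$ with $w_\ell\leq|U|$, and collect the squares of that level which meet $U$.
As $|U|<w_{\ell-h}<mn^{h-\ell}$, there are at most $(mn^h+2)^2$ of them, and each
satisfies $|Q|_d\leq2\eta(3)|U|_d$ by \eqref{eq:diam}. So the family $\mathcal F$
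of all collected squares satisfies
\begin{equation}\label{eq:cover}
  \sum_{Q\in\mathcal F}|Q|_d^\beta\leq C_\beta\sum_{U\in\mathcal U}|U|_d^\beta
  \qquad\text{for all }\beta>0,
\end{equation}
with $C_\beta$ independent of $\mathcal U$. The random sequence shrinks to a point
of $X$, which lies in some $U$. The sequence therefore always contains a member of
$\mathcal F$, and
\begin{equation}\label{eq:hit}
  1\leq\sum_{Q\in\mathcal F}P(Q)\leq C\sum_{Q\in\mathcal F}\frac{|Q|_d^\alpha}{N(Q)}.
\end{equation}
Since $N(Q)\geq1$, \eqref{eq:cover} and \eqref{eq:hit} give $\dimh(X,d)\geq\alpha$.
Letting $\alpha\to1$ settles the case $\tau=\infty$.

If $\tau<\infty$, take $\sigma>\tau$, so that $S\coloneqq\sum_iN_i^{-\sigma}<m/n$,
and let $t=1+1/\sigma$. Then
\[
  \sum_{\ell\geq1}\sum_{Q\in\QQ_\ell}N(Q)^{-1-\sigma}
  =\sum_{\ell\geq1}S^\ell m^{K(\ell)-\ell}
  \leq\sum_{\ell\geq1}\Bigl(\frac{Sn}{m}\Bigr)^\ell<\infty.
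\]
H\"older's inequality with exponents $t$ and $1+\sigma$, applied to \eqref{eq:hit},
now bounds $\sum_{Q\in\mathcal F}|Q|_d^{\alpha t}$ from below by a positive
constant independent of $\mathcal U$. By \eqref{eq:cover},
$\dimh(X,d)\geq\alpha t$. Letting $\alpha\to1$ and $\sigma\to\tau$ completes the
proof.
\end{proof}

\section*{AI disclosure}
The arguments and the text of this article were produced by an AI model.

\end{document}
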